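# Slow dynamics of the Ising p-spin glass: the dynamical transition and its exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equilibrium Glauber dynamics of the Ising $p$-spin model for every $p\ge3$. We prove that, for infinitely many spins, the correlation function decays to zero exactly above the predicted dynamical temperature $T_D$, and we identify its plateau between $T_D$ and the static transition. We then prove the two power laws of mode coupling theory, and the divergence $(T-T_D)^{-\gamma+o(1)}$ of the relaxation time, with the exponents conjectured from the replica method. We start by reducing the system to one spin in a Gaussian bath. Next we derive a mode coupling relation with a controlled error. Finally we extract the exponents from a comparison principle.

## 1 Introduction

The $p$-spin model is one of the simplest microscopic models of a glass. Parisi's lectures [1] describe, at a heuristic level, its evolution from an equilibrium configuration. The properties which we want to establish are the following:

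- Above a temperature $T_D$, higher than the static critical temperature $T_c$, the overlap with the initial configuration decays in a time independent of the number $N$ of spins.
- Between $T_c$ and $T_D$ the overlap tends to a positive value, which can be computed from the statics.
- When $T$ decreases to $T_D$ the relaxation follows mode coupling theory, and the relaxation time diverges as a power of $T-T_D$.

This picture goes back to [2]. For spherical spins the correlation obeys a closed mode coupling equation [3], and the dynamical equations have been derived rigorously [4]. The long time limit of a mode coupling equation is known to be its largest fixed point [5]. The power laws are usually obtained by asymptotic expansion [6].

For Ising spins no such equation is available. The exponents were predicted from a static replica computation in [7, 8]. Rigorous results give fast mixing at sufficiently high temperature [9], and shattering or slow mixing for large $p$ [10, 11, 12]. The closest of them to the transition is [11], which reaches $T_D$ from below to leading order as $p\to\infty$. Mean field limits of Ising dynamics were proved in other settings in [13]. For $p=2$, Szamel [14] recently derived an equilibrium one-spin process by a non-rigorous cavity argument.

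Here we prove the three properties for every $p\ge3$, starting from the microscopic dynamics and sending $N\to\infty$ first. The values of $T_D$ and of the exponents are the predicted ones. To our knowledge, neither the location of the transition nor any of the exponents had been proved for Ising spins.

In section 2 we define the model and state the results. In section 3 we pass from $N$ spins to one. In section 4 we find what replaces the mode coupling equation and we compute the plateau. In section 5 we obtain the exponents. In section 6 we list what remains open.

## 2 The Ising p-spin model

### 2.1 The definition of the model

Fix $p\ge3$. There are $N$ spins $\sigma_i=\pm1$, and the Hamiltonian is given by

$$U\equiv-\beta H=\alpha\sum_{|I|=p}J_I\sigma_I,\qquad \sigma_I=\prod_{i\in I}\sigma_i,\qquad \alpha^2=\frac{\beta^2p!}{2N^{p-1}},$$

where the $J_I$ are independent standard Gaussians. We write

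$$\partial_jf=\tfrac12\big(f|_{\sigma_j=1}-f|_{\sigma_j=-1}\big),\qquad |\nabla f|^2=\sum_j(\partial_jf)^2,\qquad \|\nabla f\|=\max_\sigma|\nabla f|.$$

The local fields are $h_j=\partial_jU$. In the heat bath dynamics spin $j$ flips at rate $c_j=(1-\sigma_j\tanh h_j)/2$, so that

$$Lf=\sum_j(\tanh h_j-\sigma_j)\,\partial_jf,\qquad P_t=e^{tL}.$$

We draw $\sigma(0)$ from the Gibbs measure $e^U/\mathcal Z$ and study

$$q_N(t)=\frac1N\sum_i\sigma_i(0)\sigma_i(t).$$

The letters $K,c$ denote positive constants which may change from line to line. They do not depend on $N$, and they are uniform for $\beta$ in compact subsets of $(0,\infty)$.

### 2.2 Equilibrium properties of the model

Let $Y$ be Gaussian with mean and variance both equal to $\Lambda$. Define

$$\psi(\Lambda)=E\tanh Y,\qquad \psi_k(\Lambda)=E\,\mathrm{sech}^{2k}Y,\qquad \kappa(\Lambda)=\tfrac12E(\tanh''Y)^2.$$

The density of $Y$ is $e^Y$ times an even function, so $Eg(Y)=E[g(Y)\tanh Y]$ for odd $g$. Together with $\frac{d}{d\Lambda}Eg=E(g'+g''/2)$, this gives

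$$\psi=E\tanh^2Y,\qquad\psi'=\psi_2,\qquad\psi''=4\psi_2-6\psi_3,\qquad\kappa=2(\psi_2-\psi_3).\tag{1}$$

We also set

$$\Phi(q)=\tfrac12p\beta^2q^{p-1},\qquad F=\psi\circ\Phi,\qquad \mu=\tfrac12\psi'(\Phi)\,\Phi''+\kappa(\Phi)\,\Phi'^2.$$

In the replica theory $q=F(q)$ is the equation for the overlap inside a valley.

**Lemma 1.** *There are $\beta_D=1/T_D$ and $q_D\in(0,1)$ with the following properties. For $\beta<\beta_D$ we have $F(q)<q$ on $(0,1]$. At $\beta_D$ the same holds except at $q_D$, where $F=q_D$, $F'=1$ and $F''<0$. For $\beta>\beta_D$ there are positive fixed points. The number*

$$\lambda=\frac{2(\psi_2-\psi_3)+(p-2)\psi_2^2/(2q_D)}{\psi_3},\tag{2}$$

*evaluated at $\beta_D$ and $\Lambda=\Phi(q_D)$, satisfies*

$$\tfrac12<\lambda<1,\qquad k_0\equiv\frac1\lambda-1=-\frac{F''(q_D)}{2\mu(q_D)}.$$

*Proof.* We have $1-\psi=e^{-\Lambda/2}E\,\mathrm{sech}(\sqrt\Lambda\,\zeta)$ with $\zeta$ standard Gaussian. The Fourier representation of sech gives

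$$\psi'(\Lambda)=\tfrac14\int_{\mathbb R}\Pi(y)\,e^{-\Lambda(1+y^2)/2}dy,\qquad \Pi(y)=\frac{1+y^2}{\cosh(\pi y/2)}=\prod_{n\ge1}\Big(1+\frac{y^2}{(2n+1)^2}\Big)^{-1}.\tag{3}$$

Put $g(u)=\psi(e^u)$. Then

$$g'(u)=\tfrac12e^{u-e^u/2}\int_{\mathbb R}e^v\,\Pi(e^v)\exp(-e^{u+2v}/2)\,dv.$$

The integrand is log-concave in $(u,v)$, so by Prékopa's theorem the integral is log-concave in $u$. The prefactor then makes $g''/g'$ strictly decreasing. Hence $g'=\int_{-\infty}^u(g''/g')g'>gg''/g'$, that is $(\log g)''<0$.

With $e^u=\Phi(q)$, the inequality $F(q)\ge q$ reads

$$\log(p\beta^2/2)\ge u-(p-1)\log g(u).$$

The right side has positive second derivative and diverges at both ends. Its minimum defines $\beta_D$ and $q_D$, and the statements on $F$ follow.

At this point $\psi'\Phi'=1$. By (1), $\mu-F''/2=\psi_3\Phi'^2$ and $\lambda=\mu/(\mu-F''/2)$. This gives the formula for $k_0$, and $\lambda<1$.

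Finally $\Pi$ decreases in $|y|$, so (3) gives $-\psi''/\psi'\le\frac12+\frac1{2\Lambda}$. Since $\psi_2/q_D=1/((p-1)\Lambda)$, we find

$$\frac{5\psi_3}{\psi_2}\le\frac{15}4+\frac5{12\Lambda}<4+\frac1{2\Lambda}\le4+\frac{(p-2)\psi_2}{q_D},$$

which is $\lambda>1/2$. ∎

We use one result on the statics, due to Chen [15]. One has $N^{-1}\log(\mathcal Z/E\mathcal Z)\to0$ in probability if and only if

$$\int_0^r\Phi'(q)\,(F(q)-q)\,dq\le0\quad\text{for all }r\in(0,1].$$

(The terms with repeated indices, kept in [15], do not affect this limit.) The condition defines an interval $\beta\le\beta_c=1/T_c$. Lemma 1 and continuity give $\beta_c>\beta_D$.

### 2.3 Dynamical properties of the model

**Theorem 1.** *Let $0<\beta\le\beta_c$. For every $t$, $q_N(t)$ converges in probability to a non-random limit $C(t)$. Moreover $C(\infty)$ is the largest solution of $q=F(q)$ in $[0,1]$. In particular $C(\infty)=0$ if and only if $T>T_D$.*

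By Lemma 1 there are unique $a\in(0,\frac12)$ and $b\in(0,1)$ such that

$$\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}=\lambda.$$

We put $\gamma=\frac1{2a}+\frac1{2b}$.

**Theorem 2.** *At $T=T_D$ we have $C(t)-q_D=t^{-a+o(1)}$ as $t\to\infty$. If $\epsilon=\beta_D-\beta\downarrow0$ and $t=\epsilon^{-x}$, there are three regimes:*

- *For $0<x<1/(2a)$, $\;C(t)-q_D=\epsilon^{ax+o(1)}$.*
- *For $1/(2a)<x<\gamma$, $\;q_D-C(t)=\epsilon^{b(\gamma-x)+o(1)}$.*
- *For $x>\gamma$, $\;C(t)\to0$.*

*Hence the time at which $C$ reaches any fixed level in $(0,q_D)$ is*

$$\tau=(T-T_D)^{-\gamma+o(1)}.$$

Formula (2) is the ratio $w_2/w_1$ predicted in [7, 8]. For $p=3$ the values tabulated in [8] are $T_D=0.682$, $\lambda=0.743$, $a=0.308$ and $b=0.570$, so that $\gamma\approx2.5$.

## 3 From many spins to one spin

### 3.1 The definition of the one-spin model

Let $\nu$ be a finite measure on $[0,\infty)$ with finite second moment, and let $M(t)=\int e^{-\omega t}d\nu(\omega)$. Take a uniform spin $s=\pm1$. Independently, take centred Gaussian variables $\tilde X(\varphi)$, indexed by $\varphi\in L^2(\nu)$, with covariance $\int\varphi\tilde\varphi\,d\nu$. The bath and the local field are

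$$X(\varphi)=\tilde X(\varphi)+s\int\varphi\,d\nu,\qquad h=X(1).$$

We denote this law by $E$. It has density $\rho=e^{sh-M(0)/2}$ with respect to the law $E_0$ in which $X$ is centred and independent of $s$.

The generator is $\mathcal L=\mathcal L_b+\mathcal L_f$:

- $\mathcal L_b$ moves the bath at fixed $s$. It is the Ornstein–Uhlenbeck generator with $e^{t\mathcal L_b}\tilde X(\varphi)=\tilde X(e^{-\omega t}\varphi)$.
- $\mathcal L_f$ flips the spin at fixed $X$: $\;\mathcal L_fg=(\tanh h-s)\partial_sg=E[g|X]-g$.

Let $\mathcal L_0$ be the Ornstein–Uhlenbeck generator centred at $X=0$. Let $\mathcal D$ be its squared gradient, defined by the chain rule and by $\mathcal D(X(\varphi),X(\tilde\varphi))=\int\omega\varphi\tilde\varphi\,d\nu$. Then $\mathcal L$ is self-adjoint and

$$\mathcal L_bg=\mathcal L_0g+s\,\mathcal D(h,g),\qquad -E[g\mathcal Lg]=E\,\mathcal D(g,g)+E\,\mathrm{Var}(g|X).\tag{4}$$

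**Proposition 2.** *For each $\beta$ there is exactly one completely monotone function $C$ such that*

$$C(t)=E[s\,e^{t\mathcal L}s],\qquad M(t)=\Phi(C(t)).\tag{5}$$

*It is continuous in $\beta$. For $\beta\le\beta_c$ it is the limit in probability of $q_N(t)$.*

For $p=2$, (5) is the process proposed in [14]. The rest of this section is the proof.

### 3.2 Self-averaging

We use planting, as in [11]. Let $\mathbb P$ be the law of $(J,\sigma(0))$ reweighted by $\mathcal Z/E\mathcal Z$. Given $J$, the configuration still has the Gibbs distribution. Given $\sigma(0)$, the variables $J_I\sigma_I(0)$ are independent Gaussians of mean $\alpha$ and variance 1.

Let $\mathcal G$ be the set of $J$ for which the matrix $A_{jk}=\partial_j\partial_kU$ has operator norm at most $K$ at every $\sigma$. For a fixed $\sigma$ and a unit vector $v$, the Gaussian $v\cdot Av$ has mean $O(1)$ and variance $O(1/N)$. A union bound over $\sigma$ and over a net of vectors gives $\mathbb P(\mathcal G^c)\le e^{-N}$ for large $K$.

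On $\mathcal G$ we have a gradient bound of Bakry–Émery type [16]:

$$|\nabla P_tf|^2\le e^{Kt}P_t|\nabla f|^2.\tag{6}$$

To prove it, put $u=P_tf$, $u_j=\partial_ju$, $u_{jk}=\partial_j\partial_ku$ and $B_{jk}=\partial_j\tanh h_k$. The product rule gives

$$(\partial_t-L)|\nabla u|^2=-2|\nabla u|^2+2\sum_{jk}B_{jk}u_j(u_k-2\sigma_ju_{jk})-4\sum_{jk}c_ku_{jk}^2.$$

Now $B_{jk}=A_{jk}\,\mathrm{sech}^2h_k+O(A_{jk}^2)$. The remainder has bounded row and column sums, so $B$ has bounded norm. Also $|B_{jk}|\le K|A_{jk}|c_k$, because $\mathrm{sech}^2h_k\le4c_k$ and $A_{jk}$ is bounded. Therefore

$$4|B_{jk}u_ju_{jk}|\le4c_ku_{jk}^2+KA_{jk}^2u_j^2.$$

We obtain $(\partial_t-L)|\nabla u|^2\le K|\nabla u|^2$, which implies (6).

There are two consequences. First,

$$P_tf^2-(P_tf)^2=\int_0^tP_{t-r}\sum_k4c_k(\partial_kP_rf)^2\,dr\le K_t\|\nabla f\|^2.\tag{7}$$

Second, two sets of couplings satisfy $\|\nabla(U-\tilde U)\|\le K|J-\tilde J|$. On $\mathcal G$, Duhamel's formula then gives

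$$|P_tf-\tilde P_tf|\le K_t|J-\tilde J|\,\|\nabla f\|.$$

Take for $f$ the overlap with $\sigma(0)$, so that $\|\nabla f\|=N^{-1/2}$. The mean of $q_N(t)$ given $(J,\sigma(0))$ is then a $K_tN^{-1/2}$-Lipschitz function of $J\in\mathcal G$. Extend it to all $J$ with the same constant and apply Gaussian concentration. It deviates from $C_N(t)=\mathbb Eq_N(t)$ by a fixed amount with exponentially small $\mathbb P$-probability.

For $\beta\le\beta_c$ we have $\mathcal Z/E\mathcal Z=e^{o(N)}$ with high probability, so exponentially rare events under $\mathbb P$ are also rare under the original law. With (7), we conclude that $q_N(t)-C_N(t)\to0$ in probability under $\mathbb P$, and for $\beta\le\beta_c$ under the original law as well.

### 3.3 Removing one spin

By reversibility $C_N$ is the Laplace transform of a probability measure with mean at most 1. We pass to a subsequence along which $C_N\to C$, and we show that $C$ solves (5).

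Write $s=\sigma_N$. In this subsection primes refer to the system without $s$, and gradients are taken in the remaining spins $\sigma'$. We have

$$U=U'(\sigma')+sh,\qquad h=\hat J\cdot e(\sigma'),$$

where $\hat J$ are the couplings of $s$ and $e=(\alpha\sigma'_I)_{|I|=p-1}$. Directly from this definition,

$$|L'e|\le K,\qquad|\partial_je|^2\le K/N,\qquad e(\sigma')\cdot e(\tilde\sigma')=\Phi(\sigma'\cdot\tilde\sigma'/N)+O(1/N).$$

Moreover $\mathbb P=\rho\,\mathbb P_0$ with $\rho=e^{sh-|e|^2/2}$. Under $\mathbb P_0$ the pair $(J',\sigma')$ has its planted law, $s$ is uniform, $\hat J$ is standard Gaussian, and the three are independent.

On $\mathcal G$ the smaller system satisfies the same bound on $A$; call that event $\mathcal G'$. If $f$ does not depend on $s$, then $|(L-L')f|\le|\nabla h||\nabla f|\le K|\nabla f|$ on $\mathcal G$. Hence $|P_tf-P'_tf|\le K_t\|\nabla f\|$, and the overlap of the smaller system also converges to $C(t)$. This holds under $\mathbb P_0$ too, since the law of $(J',\sigma')$ is the same.

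*The bath.* Let $\varphi$ be a finite linear combination of the functions $e^{-\omega t}$, $t\ge0$, and put $x_\varphi=\hat J\cdot\varphi(-L')e$. Under $\mathbb P_0$, given $J'$ and the trajectory of the smaller system, these variables are centred Gaussians.

Take $\varphi=e^{-\omega t}$, $\tilde\varphi=e^{-\omega\tilde t}$ and $r\ge0$. By reversibility, the covariance of $x_\varphi(\sigma'(0))$ and $x_{\tilde\varphi}(\sigma'(r))$ is a conditional expectation of $e(\sigma'(-t))\cdot e(\sigma'(r+\tilde t))$. It is bounded, and it tends in probability to $M(t+r+\tilde t)$, where $M=\Phi(C)$. So the two-time laws of the $x_\varphi$ converge, with all exponential moments, to those of $X(\varphi)$ under $\mathcal L_0$. The bound on $L'e$ shows that $\nu$ has finite second moment.

Call $g=1_{s=\pm1}e^{x_\varphi}$ a test function, and use the same letter for $1_{s=\pm1}e^{X(\varphi)}$. Then $e^{\delta\mathcal L_0}g$ is a multiple of a test function. Expanding the square and using the two-time laws, we get

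$$\mathbb E_0\big(P'_\delta g-e^{\delta\mathcal L_0}g\big)^2\to0.\tag{8}$$

Summing (6) over the components of $e$ shows that on $\mathcal G'$ the Gaussian vector $\nabla x_\varphi$ has bounded mean square. Its norm therefore has bounded exponential moments. The Gaussian $L'x_\varphi$ has bounded variance. It follows that on $\mathcal G'$ all moments of $|\nabla g|$ and of

$$L'g=g\big[L'x_\varphi+O(|\nabla x_\varphi|^2e^{2|\nabla x_\varphi|})\big]$$

are bounded.

*The resolvent.* For a large fixed $z$ put $f_N=1_{\mathcal G}\,z(z-L)^{-1}s$. Then $|f_N|\le1$, and $\|\nabla f_N\|\le2$ by (6). Along a further subsequence $f_N$, $s$ and the $x_\varphi$ converge jointly in law. (A diagonal argument suffices, since $P'_th$ is uniformly Lipschitz in $t$ in $L^2$.) Let $f(s,X)$ be the conditional mean of the limit of $f_N$.

For any two test functions we claim that

$$\mathbb E_0[f_N\,\tilde g\,L'g]\to E_0[f\,\tilde g\,\mathcal L_0g].\tag{9}$$

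Indeed $0\le\omega-(1-e^{-\delta\omega})/\delta\le\sqrt\delta\,\omega^{3/2}$. By the spectral theorem, replacing $L'$ with $(P'_\delta-1)/\delta$ costs at most

$$K\sqrt\delta\;\big(\mathbb E_0|\nabla(f_N\tilde g)|^2\big)^{1/2}\big(\mathbb E_01_{\mathcal G'}(L'g)^2\big)^{1/2}=O(\sqrt\delta).$$

We then let $N\to\infty$ using (8), and finally $\delta\to0$.

The resolvent equation, tested against $g$, reads

$$z\,\mathbb E[(s1_{\mathcal G}-f_N)g]=\mathbb E\Big[2\sum_{j<N}c_j\,\partial_jf_N\,\partial_jg\Big]-\mathbb E[f_N\mathcal L_fg].$$

We may replace $c_j$ by $c'_j$. In fact $|c_j-c'_j|\le|\partial_jh|$, and $\max_j|\partial_jh|\to0$ in all moments because each $\partial_jh$ has variance $O(1/N)$ under $\mathbb P_0$. By the symmetry of $L'$, the first term on the right becomes

$$\tfrac12\mathbb E_0\big[f_N\big(gL'\rho-\rho L'g-L'(\rho g)\big)\big].$$

By (9) and (4) this tends to $-E[f\mathcal L_bg]$. Thus $E[f\,(z-\mathcal L)g]=zE[sg]$.

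The span of the test functions is dense, lies in the domain of $\mathcal L_b$, and is invariant under $e^{t\mathcal L_b}$. It is therefore a core for $\mathcal L_b$ and for its bounded perturbation $\mathcal L$. Hence $f=z(z-\mathcal L)^{-1}s$. By symmetry among the sites, $E[sf]=z\int_0^\infty e^{-zt}C(t)\,dt$. This holds for all large $z$, and (5) follows.

### 3.4 Uniqueness

In the one-spin model $s$ is resampled at the times of a Poisson process of rate 1. At a flip $X$ is unchanged, so $\tilde X$ jumps and then relaxes linearly. Therefore

$$h(t)=\xi(t)+M(0)\,s(t^-)-\sum_{t_i<t}\big(s(t_i)-s(t_i^-)\big)M(t-t_i),$$

where $\xi$ is an independent centred Gaussian process with covariance $M$.

Given $s(0)$ and $k$ resampling times, a spin history has probability $E\prod_{i\le k}\frac12(1+s(t_i)\tanh h(t_i))$. Suppose that $M$ changes by at most $d$ on $[0,t_0]$, with $t_0\le1$. By Gaussian interpolation this probability changes by at most $Kk^2d$. We sum over the $2^k$ histories and over $k\ge1$ with Poisson weights. For two solutions of (5) we obtain

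$$\sup_{[0,t_0]}|C-\tilde C|\le Kt_0\Big(\sup_{[0,t_0]}|C-\tilde C|+|\beta-\tilde\beta|\Big).$$

For small $t_0$ this gives uniqueness and continuity on $[0,t_0]$. Both extend to all times, because these Laplace transforms form a compact family and are determined by their values on an interval. Proposition 2 is proved.

## 4 Mode coupling theory for Ising spins

For $z>0$ we introduce the time average $\langle u\rangle=\int_0^\infty ze^{-zt}u(t)\,dt$, and

$$\Theta(z)=\langle C\rangle,\qquad\Sigma(z)=\langle(C-\Theta)^2\rangle,\qquad\Sigma_3(z)=\langle|C-\Theta|^3\rangle.$$

The following relations replace the closed equation of the spherical model.

**Proposition 3.** *For all $z>0$,*

$$\Theta-F(\Theta)\ge c\,\Theta^{p-3}\,\Sigma,\tag{10}$$

$$\big|\Theta-F(\Theta)-\mu(\Theta)\Sigma\big|\le K\Big(z+\sqrt{\Sigma\,(\Sigma_3+z)}\Big).\tag{11}$$

### 4.1 Time averages of the memory

Put $\theta=z/(z+\omega)$ and $\varphi_t=(1-\theta)e^{-\omega t}$. Define

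$$\Lambda=\langle M\rangle=\int\theta\,d\nu,\qquad V=\int\theta(1-\theta)\,d\nu=z\frac{d\Lambda}{dz},$$

$$n_1(t)=\int\theta\varphi_t\,d\nu,\qquad n_2(t)=\int(1-\theta)\varphi_t\,d\nu,\qquad n=n_1+n_2.$$

We write $S_k=\langle n^k\rangle$ and $S_*=\langle n_2^2\rangle$. Note that $S_1=V$.

For two frequencies let $\theta_2=z/(z+\omega+\tilde\omega)$. Then $\theta_2-\theta\tilde\theta=(1-\theta)(1-\tilde\theta)\theta_2$. Integrating this identity, with and without the extra weight $(1-\theta)(1-\tilde\theta)$, gives

$$\langle(M-\Lambda)^2\rangle=\iint(1-\theta)(1-\tilde\theta)\,\theta_2\,d\nu\,d\nu=S_2=V^2+S_*.\tag{12}$$

Hence $V^2\le S_2\le M(0)V$. Since $1-e^{-\omega t}\le(1+zt)(1-\theta)$, we also have

$$0\le n(t)=M(t)-\Lambda+\int\theta(1-e^{-\omega t})\,d\nu\le M(t)-\Lambda+(1+zt)V.\tag{13}$$

It follows that $S_2\le K\Sigma$ and $S_3\le K\Sigma_3$.

The same computations apply to $C$ in place of $M$. Together with $e^{-\omega/z}\le\theta$, they give

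$$\Sigma\le z\,\frac{d\Theta}{dz},\qquad\Theta-C(t)\le(1+zt)\sqrt\Sigma,\qquad C(1/z)\le\Theta(z).\tag{14}$$

Errors will be measured by $\Delta=\sqrt{S_2S_3}$. Because $S_2^{3/2}\le S_3\le KS_2$, each of $V^3$, $S_3$, $S_2\sqrt V$, $V\sqrt{S_3}$ and $V^2\sqrt{S_2}$ is $O(\Delta)$.

### 4.2 A first approximation

Let $R=(1-\mathcal L/z)^{-1}$, so that $\Theta=E[sRs]$. We use the dual norms

$$\|g\|_+^2=E[g(1-\mathcal L/z)g],\qquad\|r\|_-^2=E[rRr]=\sup_g\big\{2E[rg]-\|g\|_+^2\big\}.$$

We split the field into a slow and a fast part. An auxiliary standard Gaussian $\zeta$ makes the two parts independent:

$$y=X(\theta),\qquad Y=y+\sqrt V\zeta,\qquad Z=\tilde X(1-\theta)-\sqrt V\zeta.$$

Given $s$, the variable $Y$ has mean $s\Lambda$ and variance $\Lambda$. The variable $Z$ is centred, independent of $(s,Y)$, and has variance $D=M(0)-\Lambda$. Moreover $h=Y+Z+sD$.

Put $m=\tanh Y$ and $\phi(y)=E_\zeta m$. We take $\phi(y)$ as an approximation to $Rs$. From $\omega\theta=z(1-\theta)$ and an integration by parts in $\zeta$,

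$$z^{-1}\mathcal L\phi=-\phi'\tilde X(1-\theta)+V\phi''=-E_\zeta[(1-m^2)Z].$$

The residual is therefore

$$r\equiv s-(1-\mathcal L/z)\phi=E_\zeta\big[s-m-(1-m^2)Z\big].$$

Since $Rs=\phi+Rr$, we have the exact formula

$$\Theta=2E[s\phi]-\|\phi\|_+^2+\|r\|_-^2.$$

Here $E[s\phi]=Em^2=\psi(\Lambda)$ and $\|\phi\|_+^2=E\phi^2+VE\phi'^2$. The Hermite expansion in $\zeta$ gives $E_\zeta m^2=\sum_kV^k(\phi^{(k)})^2/k!$. Thus

$$\Theta-\psi(\Lambda)=\sum_{k\ge2}\frac{V^k}{k!}E(\phi^{(k)})^2+\|r\|_-^2=\kappa(\Lambda)V^2+O(V^3)+\|r\|_-^2.\tag{15}$$

In the last step we applied the same expansion to $\tanh''$ and $\tanh'''$.

In particular $\Theta\ge\psi(\Lambda)$. Taylor's formula for $q^{p-1}$ gives $\Lambda\ge\Phi(\Theta)+c\,\Theta^{p-3}\Sigma$, and $\psi'$ is bounded below on $[0,\Phi(1)]$. This proves (10).

### 4.3 The second order term

It remains to show that $\|r\|_-^2$ is close to $\kappa S_*$, where $\kappa=\kappa(\Lambda)$.

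*Terms removed by the spin flips.* If $E[w|X]=0$, then (4) gives $\|w\|_-^2\le zEw^2$. For a bounded function $v$ of $Y$, consider

$$W_v=(s-m)\exp\big((v-s)Z-(v-s)^2D/2\big)=s\,e^{-sh}\;\frac{e^{v(h-Y)+(1-v^2)D/2}}{\cosh Y}.$$

The last factor depends only on $(X,\zeta)$. The conditional law of $s$ is proportional to $e^{sh}$, so $W_v$ has zero conditional mean. The same holds for

$$w=\Big[W_v-\tfrac12(1-m^2)\,\partial_v^2W_v\Big]_{v=-m},$$

and therefore $\|E_\zeta w\|_-\le K\sqrt z$.

Expand $w$ in the Wick powers ${:}Z^k{:}$. The first three coefficients are $s-m$, $-(1-m^2)$ and $m(1-m^2)$. With $\chi=\frac12\tanh''$ we obtain $r=E_\zeta[w+\mathcal R]$, where

$$\mathcal R(s,Y,Z)=\chi(Y)\,{:}Z^2{:}+\sum_{k\ge3}r_k(s,Y)\,{:}Z^k{:},\qquad|r_k|\le\frac{K2^k}{(k-2)!}.\tag{16}$$

By its explicit form, each derivative of $\mathcal R$ in $(Y,Z)$ is $O(e^{3|Z|})$.

*Upper bound.* Dropping the flips increases the resolvent. So $\|E_\zeta\mathcal R\|_-^2\le\langle E[\mathcal R_0\mathcal R_t]\rangle$, where the bath evolves at fixed $s$ and the two times carry independent copies of $\zeta$. The cross covariances which involve $Z$ are

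$$\mathrm{Cov}(Y_0,Z_t)=\mathrm{Cov}(Z_0,Y_t)=n_1(t),\qquad\mathrm{Cov}(Z_0,Z_t)=n_2(t).$$

Multiply these three by $u\in[0,1]$. This is a convex interpolation between two covariance matrices. Each derivative of $E[\mathcal R_0\mathcal R_t]$ in $u$ inserts the operator

$$n_1(\partial_{Y_0}\partial_{Z_t}+\partial_{Z_0}\partial_{Y_t})+n_2\,\partial_{Z_0}\partial_{Z_t}.$$

At $u=0$ each $Z$ is independent of the other variables. By (16), a term survives there only if it has at least two derivatives in $Z_0$ and two in $Z_t$. Taylor's formula in $u$ gives

$$E[\mathcal R_0\mathcal R_t]=\tfrac12n_2^2\,E[\tanh''Y_0\,\tanh''Y_t]+O(n^3)\le\kappa n_2^2+Kn^3.$$

Therefore

$$\|r\|_-\le(\kappa S_*+KS_3)^{1/2}+K\sqrt z.\tag{17}$$

*Lower bound.* We use a trial function which depends on $X$ only:

$$g=\chi(y)\,Q,\qquad Q=\Big\langle X(\varphi_t)^2-\int\varphi_t^2\,d\nu\Big\rangle.$$

For functions of $X$ only, $\|g\|_+^2$ is the mean of $[g]^2\equiv g^2+\mathcal D(g,g)/z$.

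Let $\ell=\langle n\varphi_t\rangle$ and $\ell_i=\langle n_i\varphi_t\rangle$, so that $0\le\ell_i\le\ell$. By Cauchy–Schwarz, $\ell^2\le\theta(1-\theta)^2\langle n^2e^{-\omega t}\rangle$. Hence

$$\|X(\ell)\|_+^2=\int\frac{\ell^2}\theta\,d\nu+S_2^2\le\langle n^2n_2\rangle+S_2^2\le KS_3,\tag{18}$$

and the same bound holds for $\ell_1$ and $\ell_2$. At fixed $s$ the chaos decomposition of $Q$ is

$$Q=(1-\mathcal L_b/z)^{-1}\,{:}\tilde X(1-\theta)^2{:}\;+\;2s\tilde X(\ell)+S_2.$$

It gives $\|Q\|_+^2=2S_*+O(S_3)$.

Let $\nabla_\varphi$ be the directional derivative with $\nabla_\varphi X(\tilde\varphi)=\int\varphi\tilde\varphi\,d\nu$. Then $\nabla_\theta Q=2X(\ell_1)$. The Gaussian covariance formula at fixed $s$, and (18), give

$$\big|\mathrm{Cov}(\chi(y)^2,[Q]^2)\big|\le K\,E\big|\nabla_\theta[Q]^2\big|\le K\|Q\|_+\|X(\ell_1)\|_+\le K\Delta.$$

We also have $E[\chi(y)^2|s]=\kappa/2+O(\sqrt V)$. Since $\mathcal D(y,y)=zV$, the product rule gives $[g]\le|\chi(y)|\,[Q]+K\sqrt V|Q|$. Altogether

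$$\|g\|_+^2\le\kappa S_*+K\Delta.$$

Next, $E[rg]=E[\mathcal Rg]$, because $w$ has zero conditional mean. Two Gaussian integrations by parts replace ${:}Z^k{:}\,g$ by ${:}Z^{k-2}{:}\,\nabla_{1-\theta}^2g$. The coefficients in (16) are not differentiated, since $Y$ and $Z$ are uncorrelated. We have

$$\nabla_{1-\theta}^2g=2S_*\chi(y)+4V\chi'(y)X(\ell_2)+V^2\chi''(y)Q=2S_*\chi(Y)+O_{L^2}(\Delta).$$

The series $\chi(Y)+\sum_{k\ge3}r_k\,{:}Z^{k-2}{:}$ is bounded in $L^2$, and its mean over $Z$ is $\chi(Y)$. So $E[rg]=\kappa S_*+O(\Delta)$, and

$$\|r\|_-^2\ge2E[rg]-\|g\|_+^2\ge\kappa S_*-K\Delta.\tag{19}$$

Combining (12), (15), (17) and (19), we find

$$|\Theta-\psi(\Lambda)-\kappa(\Lambda)S_2|\le K\big(z+\sqrt{S_2(S_3+z)}\big).$$

Finally we expand $M=\Phi(C)$ around $\Theta$:

$$\Lambda=\Phi(\Theta)+\tfrac12\Phi''(\Theta)\Sigma+O(\Sigma_3),\qquad S_2=\Phi'(\Theta)^2\Sigma+O(\Sigma_3).$$

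This gives (11) and completes the proof of Proposition 3.

### 4.4 The plateau

We can now prove Theorem 1. When $z\to0$ we have $\Theta\to C(\infty)$ and $\Sigma\to0$. By (11), $C(\infty)$ is a fixed point of $F$.

Since $F(1)<1$, the function $C$ is not constant, and $\Sigma>0$ for every $z$. By (10), $\Theta(z)$ is never a fixed point. But $\Theta$ is continuous and tends to 1 as $z\to\infty$. It therefore stays above every fixed point, and $C(\infty)$ is the largest one. ∎

## 5 Near the dynamical transition

In this section $\epsilon=\beta_D-\beta\ge0$ is small, and $G(z)=\Theta(z)-q_D$. The function $G$ increases with $z$.

### 5.1 The scaling relation

**Lemma 4.** *There is $k_1>0$ such that, as $\epsilon+|G(z)|\to0$,*

$$\Sigma=(1+o(1))\,(k_0G^2+k_1\epsilon).\tag{20}$$

*Proof.* By Lemma 1,

$$\Theta-F(\Theta)=(1+o(1))\,\mu(q_D)\,(k_0G^2+k_1\epsilon),$$

with $k_1=\partial_\beta F/\mu$ evaluated at the transition. Then (10) gives $\Sigma\le K(G^2+\epsilon)$. In view of (11), it is enough to show that $z=o(\Sigma)$ and $\Sigma_3=o(\Sigma)$.

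At $\epsilon=0$ we have $G(z)>0$ for every $z$, by section 4.4. By continuity in $\beta$, our limit forces $z\to0$.

Formula (12), applied to $C$, shows that $\Sigma/z$ increases as $z$ decreases. At $\epsilon=0$ its limit is $\int_0^\infty(C-q_D)^2dt>0$. If this integral were finite, Cauchy–Schwarz would give $G=o(\sqrt z)$. Then $\Sigma\le KG^2=o(z)$, a contradiction. So the integral is infinite. Monotonicity in $z$ and continuity in $\beta$ now give $\Sigma/z\to\infty$ in the joint limit.

Given $\eta>0$, there is $t_\eta$ with $C(t_\eta)\le q_D+\eta$ for all small $\epsilon$. For $|G|\le\eta$, the times at which $C>\Theta$ contribute at most $zt_\eta+2\eta\Sigma$ to $\Sigma_3$. By (14) the other times contribute at most $K\Sigma^{3/2}$. Hence $\Sigma_3=o(\Sigma)$. ∎

Without the factor $1+o(1)$, (20) is Götze's scaling equation [6]. The next step extracts the exponents without assuming that $C$ behaves as a power.

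### 5.2 A comparison principle

Consider functions of the form

$$C_i(t)=\text{const}+\int(e^{-\omega t}-1_{\omega\le1})\,d\pi_i(\omega),\qquad\pi_i\ge0,$$

with $\langle C_i^2\rangle<\infty$. The class is closed under sums. It contains $C$, the functions $t^{-a'}$ and $(1+t)^{-a'}$ for $0<a'<\frac12$, and $-t^{b'}$ for $0<b'<1$.

**Lemma 5.** *If $\Theta_1\le\Theta_2$ on $[z,\infty)$, with equality at $z$, then $\Sigma_1(z)\le\Sigma_2(z)$.*

*Proof.* The difference $\Sigma_2-\Sigma_1$ is the covariance of $C_2-C_1$ and $C_1+C_2$. The first factor has mean zero at $z$, so the constants drop out, and

$$\Sigma_2-\Sigma_1=\int\frac z{z+\omega}\,(\Theta_2-\Theta_1)(z+\omega)\;d(\pi_1+\pi_2)(\omega)\ge0.\qquad∎$$

The function $t^{-x}/\Gamma(1-x)$ has mean $z^x$ and variance $k(x)z^{2x}$, where

$$k(x)=\frac{\Gamma(1-2x)}{\Gamma(1-x)^2}-1.$$

Both $k(a')$ and $k(-b')$ are strictly increasing in the exponent, and $k(a)=k(-b)=k_0<1$.

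For trial exponents $a',b'$ and constants $A,B>0$, set

$$\gamma'=\frac1{2a'}+\frac1{2b'},\qquad u=Az^{a'},\qquad v=B(\epsilon^{\gamma'}/z)^{b'}.$$

The product $u^{b'}v^{a'}$ does not depend on $z$. This gives

$$\min(u,v)\le\varrho\sqrt\epsilon\le\max(u,v),\qquad\varrho=(A^{b'}B^{a'})^{1/(a'+b')}.\tag{21}$$

Given a small $\eta>0$, Lemma 4 provides $\delta>0$ such that, whenever $\epsilon\le\delta$ and $|G|\le\delta$,

$$(k_0-\eta)G^2+k_1\epsilon/2\le\Sigma\le(k_0+\eta)G^2+2k_1\epsilon.\tag{22}$$

*Upper bound.* Take $a'<a$ and $b'<b$, and choose $\eta$ with $k(a'),k(-b')\le k_0-2\eta$. We compare $C$ with

$$\tilde C(t)=q_D+\frac{A\,t^{-a'}}{\Gamma(1-a')}-\frac{B\,(\epsilon^{\gamma'}t)^{b'}}{\Gamma(1+b')}.$$

Its mean is $q_D+u-v$, and its variance is at most $(k_0-2\eta)(u+v)^2$. Let $z_1$ be the point where $u-v=-\delta$. It is of order $\epsilon^{\gamma'}$; if $\epsilon=0$ we put $z_1=0$.

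Choose $z_0$ such that $G(z_0)\le\delta$ for all small $\epsilon$, and take $A=2z_0^{-a'}$. For small $\epsilon$ we then have $G<u-v$ on $[z_0,\infty)$.

Suppose that $G=u-v$ at some $z\ge z_1$, and take the largest such $z$. There $|G|\le\delta$, so Lemma 5 and (22) give

$$\eta(u^2+v^2)+k_1\epsilon/2\le4uv.$$

This is impossible if $\epsilon=0$, since then $v=0$. Otherwise it forces $\max(u,v)\le(4/\eta)\min(u,v)$, and (21) gives $k_1/2\le16\varrho^2/\eta$. That is false if $B$ is small. Therefore

$$G(z)\le Kz^{a'}-c\,(\epsilon^{\gamma'}/z)^{b'}\quad\text{for }z\ge z_1,\tag{23}$$

and $G(z_1)\le-\delta$ when $\epsilon>0$.

*Lower bound.* Take $a<a'<\frac12$ and $b<b'<1$, and choose $\eta$ with $k(a'),k(-b')\ge k_0+3\eta$. In $\tilde C$ replace $t^{-a'}$ by $(1+t)^{-a'}$. Call $\tilde u$ the mean of the resulting term, and define $z_1$ by $\tilde u-v=-\delta$.

As $z\to0$, dominated convergence shows that $\tilde u\sim u$ and that the variance of this term is asymptotic to $k(a')u^2$. The two terms of $\tilde C$ are both decreasing, hence positively correlated. So there is $z_0$, independent of $A$ and $B$, such that for $z\le z_0$

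$$u/2\le\tilde u\le u,\qquad\tilde\Sigma\ge(k_0+2\eta)(\tilde u^2+v^2).$$

Choose $A$ so that $A/\Gamma(1-a')<\min(\delta,G(z_0))$ for all small $\epsilon$. Then $G>\tilde u-v$ on $[z_0,\infty)$.

At a largest point of contact $z\ge z_1$ we would again have $|G|\le\delta$. Lemma 5 and (22) would give

$$\eta(\tilde u^2+v^2)\le2k_1\epsilon.$$

This is impossible if $\epsilon=0$, and otherwise it contradicts (21) when $B$ is large. Therefore

$$G(z)\ge c\,z^{a'}-K(\epsilon^{\gamma'}/z)^{b'}\quad\text{for }z_1\le z\le z_0.\tag{24}$$

### 5.3 The three time regimes

In (23) and (24) the exponents can be taken arbitrarily close to $a$ and $b$. We now return to the time variable and prove Theorem 2.

*Approach to the plateau.* Let $t=\epsilon^{-x}$ with $0<x<1/(2a)$, or let $\epsilon=0$ and $t\to\infty$. Fix $a_-<a<a_+$. By (14) and (23), for all $t'\le t$,

$$C(t')-q_D\le G(1/t')\le Kt'^{-a_-}.$$

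This is the upper bound. Since $C$ decreases, it also gives

$$G(z)\le Kz\,t^{1-a_-}+(C(t)-q_D)_+.$$

Take $z=t^{-1-\eta}$, with $\eta>0$ so small that $x(1+\eta)<1/(2a)$. For $a_\pm$ close to $a$, (24) gives $G(z)\ge cz^{a_+}$, and $zt^{1-a_-}$ is negligible in comparison. So $C(t)-q_D\ge c\,t^{-a_+(1+\eta)}$. We let $a_\pm\to a$, and then $\eta\to0$.

*Departure from the plateau.* Let $1/(2a)<x<\gamma$ and $z=1/t$. The negative terms dominate in both (23) and (24). Hence

$$-G(z)=\epsilon^{b(\gamma-x)+o(1)},$$

which is much larger than $\sqrt\epsilon$. By (14) and (22),

$$|G|\le q_D-C(t)\le|G|+2\sqrt\Sigma\le K|G|.$$

*Final decay.* Let $x>\gamma$, and use the upper comparison with $\gamma'<x$. It gives $\Theta(z_1)\le q_D-\delta$. Fix a small $q>0$. By Lemma 1, $\Theta-F(\Theta)$ is bounded below, uniformly in $\epsilon$, while $q\le\Theta\le q_D-\delta$. In this range (11) and (14) give

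$$z\,\frac{d\Theta}{dz}\ge\Sigma\ge c_q\quad\text{for }z\le z_1.$$

Thus $\Theta(z_1/K_q)\le q$. Since $1/t\ll z_1$, we get $C(t)\le\Theta(1/t)\le q$ for small $\epsilon$. Theorem 2 is proved. ∎

## 6 Longer times and more realistic models

For the Ising $p$-spin model the dynamical transition is located at $T_D$, and the mode coupling exponents are exact. Several parts of the picture in [1] lie outside these results.

- The power laws are obtained up to $o(1)$ in the exponents. We have not determined the amplitudes or the scaling functions.
- We send $N\to\infty$ before $t\to\infty$. We therefore do not estimate the exponentially long time needed to leave a valley below $T_D$, nor the mixing time from the worst initial configuration.
- The proof uses reversibility and an equilibrium initial condition, so it does not describe aging after a quench.
- In short range models nucleation is expected to turn the transition into a crossover. That problem remains open.

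## References

1. G. Parisi, *Slow dynamics of glassy systems*, arXiv, May 1997.
2. T. R. Kirkpatrick and D. Thirumalai, Phys. Rev. B 36, 5388 (1987).
3. A. Crisanti, H. Horner and H.-J. Sommers, Z. Phys. B 92, 257 (1993).
4. G. Ben Arous, A. Dembo and A. Guionnet, Probab. Theory Relat. Fields 136, 619 (2006); A. Dembo and E. Subag, arXiv:2503.23342.
5. W. Götze and L. Sjögren, J. Math. Anal. Appl. 195, 230 (1995); T. Franosch and Th. Voigtmann, arXiv:cond-mat/0202238.
6. W. Götze, *Complex Dynamics of Glass-Forming Liquids*, Oxford University Press (2009).
7. F. Caltagirone, U. Ferrari, L. Leuzzi, G. Parisi, F. Ricci-Tersenghi and T. Rizzo, arXiv:1111.6420; G. Parisi and T. Rizzo, arXiv:1205.3360.
8. U. Ferrari, L. Leuzzi, G. Parisi and T. Rizzo, arXiv:1202.4168.
9. N. Anari, V. Jain, F. Koehler, H. T. Pham and T.-D. Vuong, *Universality of spectral independence with applications to fast mixing in spin glasses*, SODA (2024).
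10. D. Gamarnik, A. Jagannath and E. C. Kızıldağ, *Shattering in the Ising pure p-spin model* (2023).
11. A. El Alaoui, arXiv:2412.03511.
12. A. Kouraich and S. Warzel, arXiv:2605.14681.
13. M. Grunwald, Probab. Theory Relat. Fields 106, 187 (1996); Y. Dandi, D. Gamarnik, F. Pernice and L. Zdeborová, *Sequential dynamics in Ising spin glasses*, preprint.
14. G. Szamel, arXiv:2611.04078.
15. W.-K. Chen, *Phase transition in the spiked random tensor with Rademacher prior*, arXiv:1712.01777, section 4.
16. D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer (2014). An integrated version for the heat bath dynamics is used by S. Wang, arXiv:2608.22159.
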